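\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\oQ}{\overline Q}

\begin{document}

\title{Local statistics of the zeros of $\zeta^{(k)}(s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, unconditionally, the local statistics of the zeros of high derivatives of the Riemann zeta function. Let the height and then $k$ tend to infinity. Seen from a typical zero, the rescaled zeros of $\zeta^{(k)}(s)$ converge in law to the zeros of a Gaussian entire function whose covariance is given by critical multiplicative chaos. In particular, the spacings have a limiting distribution, and the proportion of simple zeros tends to $1$.
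\end{abstract}

\maketitle

\section{Introduction}

Write $\rho_k=\beta_k+i\gamma_k$ for the zeros of $\zeta^{(k)}(s)$, and $N_k(T)$ for the number of them with $0<\gamma_k\le T$. B.~C.~Berndt~\cite{Ber} showed that
\begin{equation}\label{berndt}
N_k(T)=\frac T{2\pi}\log\frac T{4\pi e}+O_k(\log T).
\end{equation}
On the Riemann hypothesis the error term was reduced by H.~Akatsuka~\cite{Aka}, A.~I.~Suriajaya~\cite{Sur} and F.~Ge~\cite{Ge}. Ge and Suriajaya~\cite{GS} then reached $O_k(\log T/\log\log T)$ for every $k$, which matches Littlewood's bound for $\zeta(s)$ itself.

Behind such estimates lies a finer question: how are the zeros arranged on the scale of their own spacing? For $\zeta(s)$ the expected answer is the GUE conjecture, known only for restricted test functions \cite{Mon,RS}. The zeros of $\zeta^{(k)}(s)$ do not lie on a line, so their statistics are two-dimensional. Their real parts were studied by N.~Levinson and H.~L.~Montgomery~\cite{LM}, J.~B.~Conrey and A.~Ghosh~\cite{CG}, K.~Soundararajan~\cite{Sou} and Y.~Zhang~\cite{Zha}, and modelled with random matrices by F.~Mezzadri~\cite{Mez}. As far as we know, no limit law for their spacings has been proved, even on the Riemann hypothesis. We prove one for large $k$, with no hypothesis.

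To describe the limit, let $h$ be the centred Gaussian field on $\R$ with covariance $2\log(1/|x-x'|)$, defined up to an additive constant. Let $h_\eps$ be its mollification at scale $\eps$, and let
$$
\mu(dx)=\lim_{\eps\to0}\eps\sqrt{\log(1/\eps)}\,e^{h_\eps(x)}\,dx
$$
be its critical multiplicative chaos. This random measure is defined up to a constant factor. Modulo such factors its law is invariant under translations and dilations. Given $\mu$, let $B_\mu$ be complex Gaussian white noise with intensity $\mu$, and put
\begin{equation}\label{F}
F(z)=\int_\R e^{(z-ix)^2/2}\,B_\mu(dx),\qquad \cZ=\{z\in\C:F(z)=0\}.
\end{equation}
The point process $\cZ$ is translation invariant, with intensity $1/2\pi$ (Lemma~\ref{limit}). Let $\cZ_0$ be its Palm version, that is, $\cZ$ seen from a typical point. With Lebesgue measure in place of $\mu$ we would get the zeros of the usual planar Gaussian entire function.

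For a zero with $\beta_k>1/2$ we form the configuration, with multiplicities,
$$
\cZ(\rho_k)=\Big\{\frac{\sqrt k\,(\rho-\rho_k)}{\beta_k-1/2}\ :\ \zeta^{(k)}(\rho)=0\Big\}.
$$
Locally finite configurations in $\C$ are given the vague topology.

\begin{thm}\label{thm1}
For every bounded continuous function $\Phi$ of configurations,
$$
\lim_{k\to\infty}\limsup_{T\to\infty}\bigg|\frac1{N_k(2T)-N_k(T)}\sum_{\substack{T<\gamma_k\le2T\\ \beta_k>1/2}}\Phi\big(\cZ(\rho_k)\big)-\E\,\Phi(\cZ_0)\bigg|=0 .
$$
Moreover,
$$
\lim_{k\to\infty}\liminf_{T\to\infty}\frac{\#\{\rho_k\text{ simple}:\ 0<\gamma_k\le T\}}{N_k(T)}=1 .
$$
\end{thm}

Taking $\Phi=1$ shows that the zeros omitted from the sum have vanishing proportion. The theorem gives, for instance, a limit law for the distance from $\rho_k$ to its nearest neighbour in units of $(\beta_k-1/2)/\sqrt k$. This contrasts with the completed function $\xi(s)$, for which repeated differentiation makes the zeros equally spaced \cite{FR,Ki}.

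We deduce Theorem~\ref{thm1} from \eqref{berndt} and the following statement about a random base point.

\begin{thm}\label{thm2}
Let $t$ and $\alpha$ be independent and uniformly distributed on $[T,2T]$ and $(0,1)$. As $T\to\infty$ and then $k\to\infty$, the zeros of
$$
z\longmapsto\zeta^{(k)}\Big(\frac12+it+\frac{k+z\sqrt k}{\alpha\log T}\Big)
$$
converge in law to $\cZ$.
\end{thm}

As in Theorem~\ref{thm1}, the inner limit is an upper limit of the error. We do not claim a limit law for fixed $k$.

Multiplicative chaos was connected with $\zeta(s)$ by E.~Saksman and C.~Webb~\cite{SW}, and with random multiplicative functions by A.~J.~Harper~\cite{Har1}. The results closest to ours concern random models. Gaussian limits with variance given by critical chaos were proved by S.~Hardy~\cite{Hardy} and by O.~Gorodetsky and M.~D.~Wong~\cite{GW} for sums of Steinhaus multiplicative functions, and by C.~Atherfold and J.~Najnudel~\cite{AN} for holomorphic multiplicative chaos. There the Gaussian comes from the independence of the large primes, or of their analogues.

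That independence is not available for $\zeta(s)$. The function in Theorem~\ref{thm2} is essentially a Dirichlet polynomial of length $T^{\min(\alpha,1-\alpha)}$, and in general we can evaluate only four of its moments. We show that four are enough. Averaging over $\alpha$ makes any limit a stationary process, and the fourth moment identifies its spectral measure as critical chaos. This measure is concentrated on sets so free of additive relations that the process must be Gaussian. The last step adapts the idea of a theorem of C.~Foia\c{s} and \c{S}.~Str\u{a}til\u{a}~\cite{FS} on Kronecker sets. We also borrow the conditioning on small primes from Harper~\cite{Har1,Har2}, and the truncated second moment method from \cite{Bere,ABR}.

\section{Lemmas}

We first study the limiting objects. Let $W$ be complex white noise on $(0,\infty)$, and for $u\ge0$ put
\begin{equation}\label{gauss}
H(x)=\int_0^1\frac{e^{-i\omega x}-1}{\sqrt\omega}\,W(d\omega),\qquad G_u(x)=\int_1^{e^u}\frac{e^{-i\omega x}}{\sqrt\omega}\,W(d\omega),\qquad V_u=2\Re G_u .
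\end{equation}
We call this the \emph{Gaussian model}. It satisfies
$$
\E\,V_u(x)V_v(x')=2\int_1^{e^{\min(u,v)}}\cos(\omega(x-x'))\,\frac{d\omega}\omega .
$$
A \emph{weight} is a continuous function $f\ll f_0$, where $f_0(x)=(1+|x|)^{-4}$. We write $\lambda(f)=\int f\,d\lambda$. We fix $\theta\in C_c^\infty(-2,2)$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$. The following facts are known; see also the survey \cite[\S2]{Pow}.

\smallskip
(A) If a centred Gaussian field $X$ has covariance $2\log(1/|x-x'|)$ plus a smooth function, then $\sqrt{\log(1/\eps)}\exp(X_\eps-\frac12\E X_\eps^2)\,dx$ converges in probability to a measure, the critical chaos of $X$ \cite{JSW}. Let $\mu_*$ be the critical chaos of $V_\infty$. We may take $h=2\Re H+V_\infty$ and $\mu=e^{2\Re H}\mu_*$.

\smallskip
(B) Let $\kappa\in C_c^\infty(-1,1)$ be even and positive definite with $\kappa(0)=1$, and let $Y_u(x)$ be centred Gaussian with
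$$
\E\,Y_u(x)Y_v(x')=2\int_0^{\min(u,v)}\kappa(e^w(x-x'))\,dw .
$$
The critical chaos $\nu$ of $Y_\infty$ is the limit in probability of $\sqrt u\,e^{Y_u-u}dx$. It has full support and no atoms \cite[Theorems 4 and 5]{DRSV}. We have $\nu=e^{Y_u-u}\nu_u$, where $\nu_u$ is built from the increments after time $u$ and has the law of $e^{-u}\nu(e^u\,\cdot)$. These increments are independent on sets at distance at least $e^{-u}$. Finally, $\PP(\nu([0,3])>K)\ll1/K$ by \cite{Won}; see \cite[Theorem 2.12]{Pow}.

\smallskip
(C) For every weight $f$, the integral $\sqrt N\int fe^{V_N-N}dx$ converges in law to $\mu_*(f)$ as $N\to\infty$. Indeed, by \cite[Theorem 1.1]{JS} a non-atomic limit in law is unchanged if the covariances are altered by an amount which is bounded and tends to $0$ uniformly away from the diagonal. With (A), this covers compactly supported $f$. For the Fourier partial sums of the log-correlated field on the circle, the analogous masses converge in $L^{1/2}$ \cite[Theorem 1.3]{JS}. So Kahane's inequality bounds $\E(\sqrt N\int_j^{j+1}e^{V_N-N}dx)^{1/2}$ uniformly in $N$ and $j$, which controls the tails of $f$.

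\begin{lem}\label{limit}
The process $\cZ$ is translation invariant, has intensity $1/2\pi$, and almost surely has no multiple points.
\end{lem}

\begin{proof}
A vertical shift of $z$ translates $\mu$. A real shift by $a$ multiplies $B_\mu$ by $e^{-iax}$ and $F$ by a function without zeros. This gives the invariance. Given $\mu$, the function $F$ is a Gaussian analytic function with
$$
\E\big(|F(a+ib)|^2\mid\mu\big)=e^{a^2}\int e^{-(x-b)^2}\mu(dx)>0 .
$$
By \cite[\S2.4]{HKPV} its zeros are simple, and their density is $1/4\pi$ times the Laplacian of the logarithm of this expression. That density is $(2+g'(b))/4\pi$, where $g(b)=\frac d{db}\log\int e^{-(x-b)^2}\mu(dx)$ is a stationary process with $g'\ge-2$.

Let $g_K=\max(-K,\min(g,K))$. Then $g_K(1)-g_K(0)\ge-2$ has mean $0$. Fatou's lemma shows that $g(1)-g(0)$ is integrable, and dominated convergence shows that its mean is $0$.
\end{proof}

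Call a measure $\lambda$ \emph{thin} if, for every bounded interval $\mathcal I$, every $\eps>0$ and every $r\ge1$, there are $\delta\in(0,\eps)$ and finitely many points $x_j$ such that
\begin{equation}\label{thin}
\lambda\Big(\mathcal I\setminus\bigcup_j[x_j-\delta,x_j+\delta]\Big)<\eps,\qquad
\Big|\sum_jc_jx_j\Big|>\frac\delta\eps\quad\text{if }c_j\in\mathbb Z,\ 0<\sum_j|c_j|\le r .
\end{equation}

\begin{lem}\label{lemthin}
Almost surely, $\mu_*$ is thin and has no atoms.
\end{lem}

\begin{proof}
The spectral densities of $V_\infty$ and $Y_\infty$ differ by a bounded, rapidly decreasing function. Hence the two fields have the same law once a suitable independent smooth field is added to each. By (A), adding such a field multiplies the chaos by a positive continuous density. So it suffices to prove that $\nu$ is thin. Fix $\mathcal I,\eps,r$, let $u\to\infty$, and put
$$
\ell=u^{0.55},\qquad m=u^{0.3},\qquad w=u+\ell,\qquad\delta=e^{-w},\qquad D_v=Y_v-2v .
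$$
Cover $\mathcal I$ by $O(e^w)$ cells $[\xi,\xi+\delta)$ with \emph{sites} $\xi\in\delta\mathbb Z$, and let $Z(\xi)=\delta^{-1}\nu_w([\xi-\delta,\xi+2\delta])$. Call $\xi$ \emph{admissible} if $D_u(\xi^*)\ge-u^{0.52}$, where $\xi^*=e^{-u}\lfloor e^u\xi\rfloor$. Call $\xi$ \emph{high} if
$$
Z(\xi)>e^{3m}\qquad\text{and}\qquad|D_v(\xi)-D_u(\xi)|\le m\quad(u\le v\le w).
$$

For $K\ge2$, the restriction of $\nu_w$ to the cells with $Z(\xi)\le K$ has mean $O(\log K)\,dx$. Indeed, it is dominated by the stationary measure $\mathbf 1\{\nu_w([x-\delta,x+\delta])\le K\delta\}\,\nu_w(dx)$, which gives a cell mass at most $\delta\min(Z(\xi),K)$, and the tail bound in (B) applies.

It follows that the cells with $Z(\xi)\le e^{3m}$ have $\nu$-mass of conditional mean $O(m\int_{\mathcal I}e^{Y_w-w}dx)$ in $\mathcal I$. By (B) this is $O(m/\sqrt w)=o(1)$ in probability, and we discard these cells. We also discard those with $Z(\xi)>e^{2w}$; with probability $1-O(e^{-w})$ there are none.

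Let $\PP_x$ be $\PP$ tilted by $e^{Y_w(x)-w}$. If further cells are discarded according to a condition that is independent of $\nu_w$ near the cell, the expected loss of mass is
$$
\ll w\sup_x\PP_x(\text{the cell of }x\text{ is discarded}).
$$
Let $\xi$ be the site of $x$. Under $\PP_x$, both $(D_v(\xi))_{v\le w}$ and $(D_v(\xi^*))_{v\le u}$ are Brownian motions of variance $2v$, up to $O(1)$. So discarding all sites which are not both admissible and high costs $O(w\exp(-cu^{0.04}))$.

Next let $5\delta<|\xi-\xi'|\le3e^{-u}$, and put $v=\max(u,\log(2/|\xi-\xi'|))$. If $\xi'$ is high, then $Z(\xi')>e^{3m}$ and $Y_w(\xi')-Y_v(\xi')\ge2(w-v)-2m$. These events are independent of each other, of $Y_w(x)$, and of $\nu_w$ on $[\xi-\delta,\xi+2\delta]$. By (B) and Chernoff's bound, their joint probability is
$$
\ll e^{-3m}e^{-(w-v)+2m}\ll e^{-m}\delta/|\xi-\xi'| .
$$
So discarding the sites which have such a high neighbour costs $O(w\ell e^{-m})$.

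The mass lost so far tends to $0$ in probability. Any two remaining sites are either within $5\delta$ of each other or more than $3e^{-u}$ apart. Choose one site $x_j$ from each cluster. The intervals $[x_j-6\delta,x_j+6\delta]$ cover the remaining cells.

By Chernoff's bound, with probability $1-o(1)$ there are at most $\exp(\ell+u^{0.53})$ admissible sites. Condition on $Y_u$. Sites more than $3e^{-u}$ apart are high independently, each with probability at most $e^{-\ell}$. For non-zero integers $c_1,\dots,c_q$, the number of admissible $q$-tuples with $|\sum c_j\xi_j|\le6\delta/\eps$ is $O_\eps(\exp((q-1)(\ell+u^{0.53})))$. Hence the $x_j$ satisfy such an inequality with $\sum|c_j|\le r$ only with probability $O_{\eps,r}(\exp(ru^{0.53}-\ell))=o(1)$. Thus \eqref{thin} holds, with $6\delta$ for $\delta$, with probability tending to $1$.
\end{proof}

Let $\cS$ be the space of complex Schwartz functions on $\R$.

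\begin{lem}\label{FS}
Let $\lambda$ be a thin measure without atoms, with $\lambda(f_0)<\infty$. Let $S$ be a random tempered distribution such that $e^{ibx}S$ has the same law as $S$ for every real $b$. Suppose that for all $\phi_1,\dots,\phi_q\in\cS$,
\begin{equation}\label{four}
\E\Big(\sum_j\big(|S(\phi_j)|^2-\lambda(|\phi_j|^2)\big)\Big)^2\le\sum_{j,l}|\lambda(\phi_j\overline{\phi_l})|^2 .
\end{equation}
Then $S$ is complex Gaussian white noise with intensity $\lambda$.
\end{lem}

\begin{proof}
We must show that $S(\phi)$ is a rotation invariant Gaussian of variance $\lambda(|\phi|^2)$. The case $q=1$ of \eqref{four} gives $\E|S(\phi)|^4\le4\lambda(|\phi|^2)^2$, so we may assume that $\phi$ is supported in a bounded interval.

Apply \eqref{thin} with $\eps\to0$ and $r=\lfloor1/\eps\rfloor$. Put $\phi_j(x)=\phi(x)\theta((x-x_j)/\delta)$ and $s_j=S(\phi_j)$. The $\phi_j$ have disjoint supports, and $\sum\lambda(|\phi_j|^2)^2\to0$ since $\lambda$ has no atoms. By \eqref{four},
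\begin{equation}\label{lind}
\sum_j|s_j|^2\to\lambda(|\phi|^2)\quad\text{and}\quad\max_j|s_j|\to0\qquad\text{in probability.}
\end{equation}

Let $b_0$ be an independent real random variable of finite variance whose characteristic function vanishes outside $[-1,1]$, and put $b=\eps b_0/\delta$. Then
$$
\E\,\lambda\Big(\big|e^{ibx}\phi-\sum_je^{ibx_j}\phi_j\big|^2\Big)\ll\eps .
$$
So $S(e^{ibx}\phi)$, which has the law of $S(\phi)$, equals $\sum e^{ibx_j}s_j+o(1)$ in probability. By \eqref{thin}, the variables $e^{ibx_j}$ have the same mixed moments up to order $r$ as independent uniform points of the unit circle. By \eqref{lind}, each conditional moment of $\sum e^{ibx_j}s_j$ given $S$ therefore tends in probability to the required Gaussian moment.
\end{proof}

We now turn to $\zeta(s)$. From here on $k\to\infty$ and $T\ge T_0(k)$, where $T_0(k)$ is as large as we please; this suffices for the iterated limit. The symbols $o(1)$, ``tight'' and ``converges'' refer to this limit. Put
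\begin{gather*}
L=\log T,\qquad n=\sqrt k,\qquad X_m=m^{-it},\qquad\lambda_m=\frac{\log m}L,\qquad\omega_m=n\lambda_m,\\
N=\lfloor\log n-30\log\log n\rfloor,\qquad\Omega=e^N,\qquad M=n/\Omega\asymp N^{30},\qquad y=T^{1/M},\\
J=\lceil\sqrt N\rceil,\qquad A=2\lceil20\log N\rceil,\qquad D=(\log N)^2 .
\end{gather*}
Thus $p\le y$ means $\omega_p\le\Omega$. An integer is \emph{rough} if it has no prime factor $p\le y$. We use the letters of \eqref{gauss} also for the sums over primes
$$
H(x)=\sum_{\omega_p\le1}\frac{X_p}{\sqrt p}(e^{-i\omega_px}-1),\qquad G_j(x)=\sum_{1<\omega_p\le e^j}\frac{X_p}{\sqrt p}e^{-i\omega_px},\qquad V_j=2\Re G_j .
$$
We write $\E_T$ for the average over $t\in[T,2T]$, and $\E$ for expectation in the Gaussian model. We write $\E_{\rm St}$ for expectation in the Steinhaus model, where the $X_p$ are independent and uniform on the unit circle and $X_m$ is completely multiplicative. Expectations include the average over $\alpha$ when it occurs. For fixed $k$ and $T\to\infty$, Mertens' theorem and the central limit theorem show that the Steinhaus sums converge in law to \eqref{gauss}, locally uniformly in $x$.

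A \emph{linear form} is an expression $U=\Re\sum_{p\le y}u_pX_p$. With $\|U\|^2=\sum|u_p|^2$ we have
\begin{equation}\label{mom}
\E_{\rm St}U^{2r}\le\frac{(2r)!}{r!}\Big(\frac{\|U\|}2\Big)^{2r}.
\end{equation}

\begin{lem}\label{good}
With probability $1-o(1)$, both for random $t$ and in the Gaussian model,
\begin{align*}
|V_j(x)|&\le2j+A&&(1\le j\le N,\ |x|\le2N^{10}),\\
|H(x)|+|G_N(x)|&\le N^2(1+|x|)^{1/4}&&(x\in\R).
\end{align*}
Also, $\sup_x|H^{(l)}(x)|(1+|x|)^{-1/4}$ is tight for each $l\ge0$.
\end{lem}

\begin{proof}
For $r\le2N$ we have $y^{2r}=T^{o(1)}$. By the mean value theorem for Dirichlet polynomials, \eqref{mom} then holds for $\E_T$ up to a factor $2$. On a unit interval we use
$$
\sup U^{2r}\le\int U^{2r}+2r\int|U^{2r-1}U'|
$$
and H\"older's inequality. For $V_j$ take $r=j+A/2$. By Stirling's formula, the probability that $|V_j|$ exceeds $2r$ on a given unit interval is
$$
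\ll re^j\big(j/(er)\big)^r\le re^{-A}.
$$
Summing over $j$ and the intervals gives the first claim.

By Mertens' theorem, the coefficients of $H(x)$ have square sum $O(\log(2+|x|))$, and those of each derivative have square sum $O(1)$. For $G_N$ and $G_N'$ the square sums are $O(N)$ and $O(\Omega^2)$. Taking $r=N$ gives the second claim, and taking $r=5$ gives the last.
\end{proof}

Until further notice, $\alpha$ is uniform on a compact interval $I\subset(0,1/2)$, and $\vartheta$ is fixed with $\max I<\vartheta<1/2$. Let $\gamma_0$ be Euler's constant, $c_N^2=e^{\gamma_0}\sqrt N/2\pi$ and $\theta_N(x)=\theta(x/N^{10})$. Define
$$
R_\vartheta(x)=\sum_{\substack{m\le T^\vartheta\\ m\text{ rough}}}\frac{X_m}{\sqrt m}e^{-i\omega_mx},\qquad
S_{k,T}(\phi)=c_N\int\phi(x)\theta_N(x)e^{G_N(x)}R_\vartheta(x)e^{in\alpha x}\,dx .
$$
Note that $\E_T|R_\vartheta(x)|^2\ll M$, and that this bound holds for any fixed $\vartheta<1$.

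\begin{lem}\label{reduce}
There is a function $F_{k,T}(z)$ with the same zeros as the function in Theorem~\ref{thm2} such that
$$
F_{k,T}(z)=S_{k,T}(K_ze^H)+o(1)
$$
in probability, uniformly for bounded $z$. Here $K_z(x)\to\alpha(2\pi)^{-1/2}e^{(z-i\alpha x)^2/2}$ locally uniformly with all derivatives, and $K_z^{(l)}(x)\ll_l\exp(-c|x|^{1/2})$.

If instead $I\subset(1/2,1)$, the same holds with the complex conjugate of $S_{k,T}(\overline{K_z}e^H)$, where $S_{k,T}$ is formed with $1-\alpha$ in place of $\alpha$.
\end{lem}

\begin{proof}
All cutoff functions in this proof have $j$-th derivative $O(C^jj!^2)$. Choose $\vartheta'\in(\max I,\vartheta)$ and a cutoff $\psi$ equal to $1$ on $(-\infty,\vartheta']$ and to $0$ on $[\vartheta,\infty)$. The approximate functional equation \cite[Theorem 4.13]{Tit} states that, for $s=\sigma+it$ with $0<\sigma<1$ and $2\pi x_1x_2=t$,
$$
\zeta(s)=\sum_{m\le x_1}m^{-s}+\chi(s)\sum_{m\le x_2}m^{s-1}+O\big(x_1^{-\sigma}\log t+t^{1/2-\sigma}x_2^{\sigma-1}\big).
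$$
Take $x_1=T^\lambda$ and average against $-\psi'(\lambda)\,d\lambda$. With $\lambda^*=\log(t/2\pi)/L$, Stirling's formula gives, for complex $u\ll_k1$,
$$
\zeta\Big(\frac12+it+\frac uL\Big)=\sum_m\frac{X_m}{\sqrt m}\psi(\lambda_m)e^{-u\lambda_m}+\chi(\tfrac12+it)\sum_m\frac{\overline{X_m}}{\sqrt m}(1-\psi)(\lambda^*-\lambda_m)e^{-u(\lambda^*-\lambda_m)}+O_k(T^{-c}).
$$
Differentiate $k$ times by Cauchy's formula at $u=(k+nz)/\alpha$, and multiply by $(-\alpha)^{-k}e^{k+nz}$. This replaces $e^{-u\lambda}$ in both sums by
$$
g_z(\lambda)=(\lambda/\alpha)^k\exp\big(-(k+nz)(\lambda/\alpha-1)\big).
$$
Only arguments $\lambda\in[0,3/2]$ occur. So both sums have the multiplier $\psi_1g_z$, for cutoffs $\psi_1$ supported in $(-\frac14\min I,2)$. In a neighbourhood of $I$ we have $\psi_1=1$ for the first sum and $\psi_1=0$ for the second. By Fourier inversion, with $\lambda=\alpha(1+v/n)$,
$$
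(\psi_1g_z)(\lambda)=\int K_z(x)e^{-in(\lambda-\alpha)x}dx,\qquad
K_z(x)=\frac\alpha{2\pi}\int\psi_1\Big(\alpha+\frac{\alpha v}n\Big)\Big(1+\frac vn\Big)^ke^{-nv-zv+i\alpha vx}dv .
$$
The entire function $(1+v/n)^ke^{-nv-zv}$ tends to $e^{-v^2/2-zv}$. Since $\frac14e^{5/4}<1$, it is $O(e^{-c|v|^2})$ within distance $1$ of the range of integration, so its $j$-th derivative is $O(j!\,e^{-cv^2})$ on that range. Integrating by parts about $c|x|^{1/2}$ times gives the stated properties of $K_z$ for the first sum. For the second sum we get the same bound with an extra factor $e^{-ck}$.

Let
$$
P(x)=\prod_{p\le y}\big(1-X_pp^{-1/2}e^{-i\omega_px}\big)^{-1},\qquad P_0=\prod_{\omega_p\le1}\big(1-X_pp^{-1/2}\big)^{-1}.
$$
The absolutely convergent series $PR_\vartheta$ contains every $m\le T^\vartheta$ exactly once. Hence the first sum equals $\int K_zPR_\vartheta e^{in\alpha x}dx$. Also $P=P_0\exp(H+G_N+\mathcal E)$, where $\mathcal E$ comes from the higher powers of primes. Trivially $\mathcal E(x)\ll N+\log(2+|x|)$. As $T\to\infty$ the mean squares of $\mathcal E$ and $\mathcal E'$ tend to $0$, so $\mathcal E\to0$ locally uniformly in probability.

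We obtain $F_{k,T}$ by multiplying through by $c_N/P_0$. The error $O_k(T^{-c})$ stays negligible, since $\log|P_0|$ has mean square $O(\log\log T)$. Assume the event of Lemma~\ref{good}, and also that $\int|R_\vartheta|f_0\le M$, which holds with probability $1-o(1)$. The range $|x|\ge N^{10}$ then contributes $O(\exp(-N^4))$. On $|x|\le2N^{10}$ we may drop $\mathcal E$, because $T$ is large in terms of $k$. What remains is $S_{k,T}(K_ze^H)$.

The conjugate of the second sum is $\int\overline{K_z}PR_{\vartheta''}e^{in(\lambda^*-\alpha)x}dx$ for any $\vartheta''\in(1-\vartheta',1)$. By the same estimates it contributes $O(\exp(-ck+O(N^4)))$.

If $I\subset(1/2,1)$, let $\psi$ fall from $1$ to $0$ inside $(1/2,\min I)$. The two sums exchange their roles. We divide by $\chi(\frac12+it)\overline{P_0}$ in place of $P_0$, and use $\lambda^*\to1$.
\end{proof}

We next truncate $e^{G_N}$. Fix a probability density supported in $[-\frac12,\frac12]$ whose $j$-th derivative is $O(C^jj!^2)$. Let $\tau_j^+$ be its convolution with the indicator of $[-2j-A-\frac12,\,2j+A+\frac12]$. For $j<J$ put $\tau_j=\tau_j^+$. For $j\ge J$ define $\tau_j$ in the same way, with the right endpoint lowered to $2j-D+\frac12$. Let
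$$
a^+=\theta_Ne^{G_N}\prod_{j\le N}\tau_j^+(V_j),\qquad a=\theta_Ne^{G_N}\prod_{j\le N}\tau_j(V_j),\qquad Q(f)=\frac{\sqrt N}\Omega\int f|a|^2dx .
$$
In the Gaussian model, the conditional expectation of $Q(f)$ given $V_1,\dots,V_{2J}$ is
$$
\oQ(f)=\sqrt N\int f\varrho\,\pi_0(V_{2J})\,dx,\qquad\varrho=\theta_N^2e^{V_{2J}-2J}\prod_{j\le2J}\tau_j(V_j)^2 .
$$
Here $\pi_0$ is the convolution of a fixed Gaussian density with a function taking values in $[0,1]$. The same formula defines $\oQ$ for the sums over primes.

\begin{lem}\label{model}
In the Gaussian model the following hold, for every weight $f\ge0$ and uniformly in $x$.
\begin{enumerate}
\item[(a)] $\E|a(x)|^2\le\Omega$, \ $\E|a'(x)|^2\ll\Omega^3$, \ and \ $\E\big(|a^+(x)|^2-|a(x)|^2\big)=o(\Omega/\sqrt N)$.
\item[(b)] $\E\big(Q(f)-\oQ(f)\big)^2=o(1)$.
\item[(c)] $\oQ(f)$ converges in law to $\mu_*(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
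(a) Tilt the measure by $e^{V_N(x)}/\Omega$. The first bound is then clear. The second follows from $|a'|\ll e^{V_N/2}(1+\sum_j|G_j'|)$, since $G_j'$ has tilted mean square $O(e^{2j})$.

Under the tilted measure, $B_u=V_u(x)-2u$ is a Brownian motion of variance $2u$. If $a(x)\ne a^+(x)$, then $B_j\le A+1$ for all integers $j\le N$, and $B_j\ge-D$ for some integer $j\in[J,N]$. Outside an event of probability $O(Ne^{-cA^2})$, the process $2A+2-B_u$ then stays positive on $[0,N]$ and is $O(D)$ at time $j$. By the reflection principle, Brownian motion started at $b>0$ stays positive until time $u$ with probability $O(b/\sqrt u)$, and does so and ends below $d$ with probability $O(bd^2u^{-3/2})$. So the tilted probability that $a(x)\ne a^+(x)$ is
$$
\ll\sum_{J\le j\le N}\frac{AD^2}{j^{3/2}}\cdot\frac D{\sqrt{N-j+1}}\ll\frac{AD^3}{\sqrt{JN}}=o(N^{-1/2}).
$$

(b) The expectation is $N\iint f(x)f(x')\mathcal C(x,x')\,dx\,dx'$, where $\mathcal C$ is the mean of the conditional covariance of $|a(x)|^2/\Omega$ and $|a(x')|^2/\Omega$. Let $j=\min(N,\lfloor\log^+(1/|x-x'|)\rfloor)$. The increments after time $j$ at $x$ and at $x'$ have covariance $O(1)$.

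If $|x-x'|\le e^{-J}$, we bound $V_j(x')$ by $2j-D+1$ and get
$$
\mathcal C\le\Omega^{-2}\E|a(x)a(x')|^2\ll e^{-2N}\cdot e^{2j-D}\cdot e^j\cdot e^{2(N-j)}=e^{j-D}.
$$
This range contributes $O(N^2e^{-D})=o(1)$.

If $|x-x'|>e^{-J}$, the same argument gives $\E\varrho(x)\varrho(x')\ll e^{j+A}$. For $l>2J$, the values of $V_l-V_{l-1}$ at $x$ and $x'$ have covariance $O(e^{J-l})$, and different $l$ are independent. Weight the law of this pair $(v,v')$ by $e^{v+v'-2}$. The resulting measure is within $O(e^{J-l})$, in total variation, of the probability measure obtained for an independent pair. Since $0\le\tau_l\le1$, the conditional covariance is $O(e^{-J}\varrho(x)\varrho(x'))$. So this range contributes $O(NJe^{A-J})=o(1)$.

(c) We have $a^+=\theta_Ne^{G_N}$ on the event of Lemma~\ref{good}, and $\sqrt N\int_{|x|>N^{10}}f=o(1)$. So (a) gives $Q(f)=\sqrt N\int fe^{V_N-N}dx+o(1)$ in probability. Now use (b) and (C).
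\end{proof}

\begin{lem}\label{transfer}
Let $Y$ be a product of boundedly many factors of the following forms, or their conjugates: $a(x)$, $a^+(x)$, $\oQ(f)$ and $e^{-\oQ(f)}$ for a fixed weight $f\ge0$, and $e^{iU}$ for $U$ the real part of a fixed linear combination of values of $H$. Let $R_1,R_2$ be Dirichlet polynomials supported on rough $m\le T^{1-\eps}$, with $\E_{\rm St}|R_j|^2\le n^{O(1)}$. Then, for every fixed $C$ and uniformly in the points $x$,
$$
\E_T\big(YR_1\overline{R_2}\big)=\E(Y)\,\E_{\rm St}\big(R_1\overline{R_2}\big)+O(n^{-C}).
$$
\end{lem}

\begin{proof}
Call a function $Y$ of $(X_p)_{p\le y}$ \emph{tame} if $|Y|\le n^{O(1)}$ and $|Y-Y'|\le Y''$ everywhere, where $Y',Y''$ are linear combinations of monomials $X_l\overline{X_m}$ with $l,m\le T^{o(1)}$, and $\E_{\rm St}(Y'')^q\ll n^{-C}$ for all fixed $q\ge1$ and $C$. A product of two tame functions is tame.

Suppose that $Y$ is tame. By the Montgomery--Vaughan mean value theorem, $\E_T$ and $\E_{\rm St}$ agree up to $O(T^{-\eps/2})$ on $Y'R_1\overline{R_2}$ and on $Y''(|R_1|^2+|R_2|^2)$. In the Steinhaus model, $Y$, $Y'$ and $Y''$ are independent of the $R_j$. This proves the formula with $\E_{\rm St}Y$, which tends to $\E Y$ as $T\to\infty$.

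It remains to show that each factor is tame. For $Y=\int e^{iU}\sigma(dU)$, with $\sigma$ a complex measure on linear forms, let
$$
[Y]=\inf_\sigma\int\exp\big(\|U\|^{1/2}/N\big)\,|\sigma|(dU).
$$
This norm is submultiplicative. The functions $\tau_j$, $\tau_j^+$ and $\tau_j^2$ have Fourier transforms $O(N\exp(-c|\xi|^{1/2}))$. The same holds for $\tau_N(v)e^{v/2}$ and $\tau_N^+(v)e^{v/2}$ with an extra factor $e^{O(N)}$, and for $\tau_{2J}(v)^2e^v\pi_0(v)$ with an extra factor $e^{O(J)}$. Fourier inversion gives
$$
[a(x)],\ [a^+(x)]\le e^{O(N\log N)},\qquad[\oQ(f)]\le e^{O(J\log N)}=n^{o(1)},\qquad[e^{-\oQ(f)}]\le\exp(n^{o(1)}).
$$
Thus every factor involves only primes up to $T^{1/M_1}$ and has norm at most $\exp(M_1^{1/10})$. Here $M_1=M$ for $a$ and $a^+$, and $M_1=ne^{-2J}$ for the others.

The forms with $\|U\|>M_1^{1/3}$ contribute at most $\exp(M_1^{1/10}-M_1^{1/6}/N)\ll n^{-C}$. For the other forms, replace $e^{iU}$ by its Taylor polynomial of degree $r-1$, where $r\asymp M_1^{3/4}$ is even. The error is at most $U^r/r!$, whose $L^q$ norm is at most $2^{-r}$ by \eqref{mom}. The monomials which occur have $l,m\le T^{r/M_1}=T^{o(1)}$, as required.
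\end{proof}

\begin{lem}\label{main}
The triple $(S_{k,T},H,\alpha)$ converges in law, in $\cS'\times C^\infty(\R)\times I$, to $(S,H,\alpha)$. In the limit, $\mu_*$, $H$ and $\alpha$ are independent, and given these, $S$ is complex Gaussian white noise with intensity $\mu_*$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{transfer} to $Y=e^{-\oQ(f)+iU}$ with $R_1=R_2=1$. With Lemmas~\ref{good} and~\ref{model}(c), this shows that $(\oQ,H,\alpha)$ converges in law to the independent triple $(\mu_*,H,\alpha)$, where measures are tested against weights.

\smallskip
\emph{Step 1: truncation.} Choose $\eta\in C_c^\infty(0,\vartheta)$ with $0\le\eta\le1$ and $\eta=1$ on an $\eps$-neighbourhood of $I$. Let $R$ be the sum $R_\vartheta$ with the weights $\eta(\lambda_m)$ inserted, and put
$$
\widetilde S(\phi)=c_N\int\phi\,a\,R\,e^{in\alpha x}dx .
$$
We claim that $S_{k,T}(\phi)-\widetilde S(\phi)\to0$ in probability.

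By Lemma~\ref{good} we may replace $\theta_Ne^{G_N}$ by $a^+$. By Plancherel's theorem in $\alpha$ and Lemma~\ref{transfer}, replacing $a^+$ by $a$ causes an error of mean square
$$
\ll\frac{\sqrt N\,M}n\int|\phi|^2\,\E|a^+-a|^2dx+o(1).
$$
This is $o(1)$ by Lemma~\ref{model}(a), since $|a^+-a|^2\le|a^+|^2-|a|^2$.

Write $\widehat g(\xi)=\int g(x)e^{-i\xi x}dx$. The terms of $R_\vartheta-R$ have $|\omega_m-n\alpha|\ge\eps n$. By Lemma~\ref{transfer} and the average over $\alpha$, they contribute a mean square $O(\E\mathcal T(\phi))+o(1)$, where
\begin{equation}\label{tail}
\mathcal T(\phi)=\frac{\sqrt N}\Omega\int_{|\xi|\ge\eps n}|\widehat{\phi a}(\xi)|^2d\xi,\qquad
\E\mathcal T(\phi)\ll\frac{\sqrt N}{\Omega n^2}\,\E\|(\phi a)'\|_2^2\ll\frac{\sqrt N}{M^2}.
\end{equation}
This proves the claim.

\smallskip
\emph{Step 2: the large primes.} Fix the function $a$, and let the $X_p$ with $p>y$ be Steinhaus variables. For $\phi_1,\dots,\phi_q\in\cS$ define $B_j$ by $\widehat{B_j}(\omega)=\eta(\omega/n)\widehat{\phi_ja}(\omega-n\alpha)$. Then $\widetilde S(\phi_j)=c_N\int B_jZ\,dx$, where
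$$
Z(x)=\prod_{y<p\le T}\big(1-X_pp^{-1/2}e^{-i\omega_px}\big)^{-1}.
$$
Moreover $\int B_j=0$, $\|B_j\|_2\le\|\phi_ja\|_2$ and $\|B_j\|_\infty^2\ll\|a\|_\infty^2\ll\Omega^2e^{-D}$.

As $T\to\infty$, Mertens' theorem gives
\begin{gather*}
\E_{\rm St}Z(x_1)\overline{Z(x_2)}\to1+\Gamma(x_1-x_2),\\
\E_{\rm St}Z(x_1)\overline{Z(x_2)}Z(x_3)\overline{Z(x_4)}\to\prod_{j=1,3}\ \prod_{l=2,4}\big(1+\Gamma(x_j-x_l)\big),
\end{gather*}
boundedly and locally uniformly. Here
$$
1+\Gamma(x)=\exp\Big(\int_\Omega^ne^{-i\omega x}\frac{d\omega}\omega\Big)=1+\int b(\omega)e^{-i\omega x}d\omega,\qquad b=\sum_{j\ge1}\frac1{j!}\Big(\frac{\mathbf 1_{[\Omega,n]}}\omega\Big)^{*j}.
$$
Now $\Omega\,b(\omega)$ is at most the value of Buchstab's function at $\omega/\Omega$, with equality for $\omega\le n$. That function is at most $1$ and tends to $e^{-\gamma_0}$. Also $\int b\le M$. Hence convolution with $\Gamma$ has norm $O(1/\Omega)$ on $L^2$, and $\|\Gamma\|_2^2\ll M/\Omega$.

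The limiting covariances of the $\widetilde S(\phi_j)$ are $C_{jl}=c_N^2\int\widehat{B_j}\,\overline{\widehat{B_l}}\,b\,d\omega$. By Plancherel's theorem,
\begin{equation}\label{cov}
C_{jl}\ll Q(f_0),\qquad C_{jl}=Q(\phi_j\overline{\phi_l})+o(Q(f_0))+O\big(\mathcal T(\phi_j)+\mathcal T(\phi_l)\big).
\end{equation}

For the fourth moment, expand the product as a sum over the subgraphs of a $4$-cycle. Subgraphs with an isolated vertex give $0$, since $\int B_j=0$. The two perfect matchings give $C_{jj}C_{ll}+|C_{jl}|^2$. Write $\|B\|_p=\max_j\|B_j\|_p$. A path with three edges gives $O(c_N^4\Omega^{-3}\|B\|_\infty^2\|B\|_2^2)$, by the operator norm bound. The full cycle is the trace of a product of four operators, each a convolution followed by a multiplication. Bounding two of them in Hilbert--Schmidt norm gives $O(c_N^4M\Omega^{-3}\|B\|_\infty^2\|B\|_2^2)$. So the limit of $\E_{\rm St}|\widetilde S(\phi_j)\widetilde S(\phi_l)|^2$ is
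\begin{equation}\label{wick}
C_{jj}C_{ll}+|C_{jl}|^2+O\Big(NMe^{-D}\,\Omega^{-1}\int f_0|a|^2dx\Big).
\end{equation}
The error has mean $o(1)$ in the Gaussian model.

\smallskip
\emph{Step 3: the limit.} Put
$$
\Delta=\sum_j\big(|\widetilde S(\phi_j)|^2-\oQ(|\phi_j|^2)\big),\qquad\Psi=e^{-\oQ(f_0)}\Psi_0 .
$$
Here $\Psi_0$ is a fixed polynomial in $\alpha$ and finitely many of the variables $e^{-\oQ(f)}$, $e^{\pm iU}$ of Lemma~\ref{transfer}, non-negative on the corresponding product of intervals and circles. Expand $\Delta^2$ as a sum of integrals. Since $2\vartheta<1$, Lemma~\ref{transfer} applies to each integrand. By \eqref{wick},
$$
\E_T(\Psi\Delta^2)=\E\bigg[\Psi\cdot\bigg(\Big(\sum_j\big(C_{jj}-\oQ(|\phi_j|^2)\big)\Big)^2+\sum_{j,l}|C_{jl}|^2\bigg)\bigg]+o(1).
$$
By \eqref{tail}, \eqref{cov} and Lemma~\ref{model}, we have $C_{jl}-\oQ(\phi_j\overline{\phi_l})\to0$ in probability. The expression in square brackets is $O(1+(Q(f_0)-\oQ(f_0))^2)$, so it is uniformly integrable by Lemma~\ref{model}(b). Therefore
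\begin{equation}\label{key}
\E_T(\Psi\Delta^2)\longrightarrow\E\Big(\Psi\sum_{j,l}|\mu_*(\phi_j\overline{\phi_l})|^2\Big),
\end{equation}
where $\Psi$ on the right is formed with $\mu_*$.

The case $q=1$, $\Psi_0=1$ shows that $S_{k,T}(\phi)$ is tight for every $\phi\in\cS$. The threshold $T_0(k)$ needed for this does not depend on $\phi$, because Lemma~\ref{transfer} is uniform in the points $x$. Tightness of every evaluation implies tightness in $\cS'$ \cite{Mit}.

Let $(S,\mu_*,H,\alpha)$ be a subsequential limit of $(S_{k,T},\oQ,H,\alpha)$. By \eqref{key}, Fatou's lemma and the Stone--Weierstrass theorem, \eqref{four} holds conditionally on $(\mu_*,H,\alpha)$, with $\lambda=\mu_*$.

Multiplying $S_{k,T}$ by $e^{ibx}$, for a fixed real number $b$, amounts to replacing $\alpha$ by $\alpha+b/n$. This leaves $\oQ$ and $H$ unchanged, and alters the law of $\alpha$ by $O(|b|/n)$ in total variation. So $e^{ibx}S$ and $S$ have the same conditional law.

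Both statements hold almost surely for countable dense sets of test functions and of $b$, and then for all of them by Fatou's lemma and continuity. Lemmas~\ref{lemthin} and~\ref{FS} now identify the conditional law of $S$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

We begin with Theorem~\ref{thm2}. It is enough to let $\alpha$ be uniform on a compact subinterval $I$ of $(0,1/2)$ or of $(1/2,1)$. Suppose first that $I\subset(0,1/2)$.

By Lemmas~\ref{good} and~\ref{reduce}, the functions $K_ze^H$ converge in law in $\cS$, locally uniformly in $z$ and jointly with the variables of Lemma~\ref{main}. The pairing of $\cS'$ with $\cS$ is continuous on compact sets. So $F_{k,T}$ converges in law, locally uniformly, to
$$
z\longmapsto\frac\alpha{\sqrt{2\pi}}\,S\big(e^{(z-i\alpha x)^2/2}e^{H(x)}\big).
$$
Given $(\mu_*,H,\alpha)$, the distribution $e^HS$ is white noise with intensity $e^{2\Re H}\mu_*=\mu$. The law of $\mu$ is invariant under the dilation $x\mapsto\alpha x$, up to a constant factor. Hence the limit has the law of \eqref{F}, up to a non-zero random factor. It does not vanish identically, so the zeros converge in law by Hurwitz's theorem.

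If $I\subset(1/2,1)$ we obtain the conjugate white noise, which has the same law. This proves Theorem~\ref{thm2}.

\medskip
For Theorem~\ref{thm1}, fix $f\in C_c(\C)$ with $f\ge0$ and $\int f\,d^2z=1$. Let $\Phi$ be a lower semicontinuous function with values in $[0,1]$, defined on the configurations which contain $0$. By Lemma~\ref{limit} and the definition of the Palm version,
$$
\E\sum_{z\in\cZ}f(z)\Phi(\cZ-z)=\frac1{2\pi}\E\,\Phi(\cZ_0).
$$

Let $\cZ_{k,T}$ be the configuration of zeros in Theorem~\ref{thm2}. A zero $\rho_k$ corresponds to the point
$$
z=z(\rho_k;t,\alpha)=\big(\alpha L(\rho_k-\tfrac12-it)-k\big)/n .
$$
If $f(z)\ne0$ and $k$ is large, then $\beta_k>1/2$ and
$$
\cZ(\rho_k)=\frac{\cZ_{k,T}-z}{1+\Re z/n}.
$$
Theorem~\ref{thm2}, Skorokhod's representation and Fatou's lemma therefore give
\begin{equation}\label{fatou}
\frac1T\sum_{\beta_k>1/2}\Phi(\cZ(\rho_k))\int_T^{2T}\!\!\int_0^1f\big(z(\rho_k;t,\alpha)\big)\,d\alpha\,dt\ge\frac1{2\pi}\E\,\Phi(\cZ_0)-o(1).
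\end{equation}

The map $(t,\alpha)\mapsto z$ is injective, and
$$
dt\,d\alpha=\frac{d^2z}{L(1+\Re z/n)}.
$$
So the double integral in \eqref{fatou} is at most $(1+o(1))/L$. It vanishes unless $\gamma_k$ is within $O(\beta_k-1/2)=O_k(1)$ of $[T,2T]$. By \eqref{berndt}, only $O_k(\log T)$ such zeros have $\gamma_k\notin(T,2T]$, while $N_k(2T)-N_k(T)\sim TL/2\pi$. We conclude that
$$
\frac1{N_k(2T)-N_k(T)}\sum_{\substack{T<\gamma_k\le2T\\ \beta_k>1/2}}\Phi(\cZ(\rho_k))\ge\E\,\Phi(\cZ_0)-o(1).
$$

If $\Phi$ is continuous, apply this to both $\Phi$ and $1-\Phi$. The two left sides add up to at most $1$, and the first assertion follows.

Finally, let $\Phi$ be the indicator that $0$ is a simple point. It is lower semicontinuous, and $\E\,\Phi(\cZ_0)=1$ by Lemma~\ref{limit}. Summing over dyadic ranges gives the second assertion. \qed

\section{Other $L$-functions}

We close with two remarks, which we do not develop here.

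The proof uses the Euler product, the approximate functional equation and the count \eqref{berndt}. It uses no information about the zeros of $\zeta(s)$. All three ingredients are available for a fixed primitive Dirichlet character $\chi$, the last by work of C.~Y.~Y{\i}ld{\i}r{\i}m~\cite{Yil}. One takes $X_p=\chi(p)p^{-it}$ and omits the primes dividing the modulus, so the same process $\cZ$ should describe the zeros of $L^{(k)}(s,\chi)$.

For an $L$-function of degree $d$, the parameter $\alpha$ ranges over $(0,d)$, and the relevant Dirichlet polynomial has length $T^{\min(\alpha,d-\alpha)}$. The fourth moment in Lemma~\ref{main} needs this length to be less than $T^{1/2}$. So the method, as it stands, can reach only a proportion $1/d$ of the zeros.

\end{document}
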